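# Nonlinear Time Series as Gaussian Experiments: Sieve Inference at the Sharp Smoothness Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simultaneous inference for nonlinear time series usually rests on a Gaussian approximation for one estimator over one class of sets. We show that a Gaussian vector can replace the time series itself. Consider a nonparametric autoregression of any order with regular, possibly non-Gaussian, innovations, or a Markov model whose whole conditional density is unknown. If the unknown function has $D$ arguments and Hölder smoothness $\beta>D/2$, the model is globally asymptotically equivalent, in Le Cam's sense and at a polynomial rate, to one draw from the Gaussian limit of a sieve estimator. Locally it is equivalent to Gaussian white noise, and this fails whenever $\beta\le D/2$. The closest earlier theorem was local, treated one lag, and required $\beta>5/2$. The main tool is a total variation central limit theorem for dependent vectors of dimension up to $n^{1/2-\delta}$, with very little added noise. Coverage guarantees and lower bounds for simultaneous confidence regions therefore transfer between the two models. As an application we find the exact asymptotic minimax width of honest bands in a first-order model.

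*Keywords:* Le Cam distance, nonparametric autoregression, method of sieves, total variation, simultaneous confidence regions

## 1 Introduction

Let $(Y_t)$ be a stationary time series and put $X_t=(Y_{t-1},\dots,Y_{t-d})$. Conditional means, quantiles, expectiles and volatilities are all features of the law of $Y_t$ given $X_t$. Sieve M-regression estimates such a feature by $\hat\theta^\top b(x)$, where $b$ is a vector of $K$ basis functions, $\rho$ is a loss, and
$$\hat\theta=\arg\min_\theta\sum_{t=1}^n\rho\big(Y_t-\theta^\top b(X_t)\big).$$
Luo and Zhou (2026) approximate the law of $\hat\theta$ by a Gaussian law over convex sets, for $K$ up to about $n^{1/4}$ or $n^{2/5}$ depending on the loss. From this they construct simultaneous confidence regions (SCRs).

A result of this kind validates particular regions built from a particular estimator. It does not cover the nonconvex events that arise when $K$ is selected from the data or coefficients are thresholded. It also does not say whether another use of the data would give a narrower region. Both questions reduce to Gaussian ones if the time series and the Gaussian vector can each be simulated from the other without knowing the parameter. This is asymptotic equivalence in the sense of Le Cam (1986), and it is the subject of this paper.

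### 1.1 Overview of our results and novelties

We treat two models. In the first, an unknown function of $X_t$ drives a regular one-parameter family, as in nonlinear AR and ARCH models. In the second, the whole conditional density is unknown, so every conditional M-functional is a function of the parameter. Let $D$ be the number of arguments of the unknown function and $\beta$ its smoothness.

Our main result, Theorem 3.3, states that for $\beta>D/2$ the series is globally equivalent to a single Gaussian vector of sieve coefficients. The map from the series to that vector consists of two scoring steps for the sieve likelihood and a small random perturbation. Theorem 3.4 shows that local equivalence to white noise holds if and only if $\beta>D/2$. Temporal dependence thus leaves the threshold known for independent Gaussian regression unchanged.

The difficulty is as follows. Near the threshold, the sieve needs almost $n^{1/2}$ functions. Its normalized score is approximately sufficient but may be discrete, so it has to be smoothed. Our sufficiency argument tolerates noise of size $n^{-1/4}$ per coordinate, which is barely larger than a single summand. A Euclidean coupling with a Gaussian vector has error of order $K/\sqrt n$ in general, and such noise cannot hide it. We show instead that the summands amplify a small amount of smoothness to smoothness of order one, in finitely many steps. This gives a total variation approximation (Theorem 3.1), and then an equivalence theorem for parametric models of growing dimension (Theorem 3.2).

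An equivalence theorem needs a fully specified family of laws. Our models are uniformly ergodic Markov models, so they are narrower than the physical dependence framework of Luo and Zhou, and the unknown function lives on a compact set. Within these models, the conclusion covers every statistical procedure.

### 1.2 Overview of related literature

For independent data, equivalence with white noise was proved by Brown and Low (1996) for Gaussian regression, by Nussbaum (1996) for density estimation, and by Grama and Nussbaum (1998, 2002) for non-Gaussian regression. These results are univariate and need $\beta>1/2$, which is sharp by Brown and Zhang (1998). Reiß (2008) reached the threshold $D/2$ for multivariate Gaussian regression. Carter (2002) compared multinomial and normal experiments by adding noise to the counts.

The closest work is Grama and Neumann (2006). They proved that first-order nonparametric autoregression is locally equivalent to regression when $\beta>5/2$, for perturbations supported on a compact interval. Neumann and Kreiss (1998) had earlier coupled local polynomial estimators in the two models. Dalalyan and Reiß (2006, 2007) treated ergodic diffusions, and Golubev, Nussbaum and Zhou (2010) treated Gaussian spectral density estimation. We know of no earlier equivalence theorem for stationary nonparametric autoregression that reaches $\beta>1/2$, allows several lags, or allows an unknown transition density.

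On simultaneous inference, see Liu and Wu (2010) for kernel estimators in time series and Cattaneo, Feng and Shigida (2025) for partitioning M-estimators with independent data. Gaussian approximations over convex sets are given by Fang and Koike (2024), Ling (2026) and Zhilova (2026) for independent sums. Liu, Yang and Zhou (2025) give convex and Wasserstein approximations for time series.

Several devices in our proofs are borrowed. The two-stage passage from local to global equivalence is Nussbaum's. Approximation by an exponential family goes back to Le Cam. Conditioning on block boundaries follows Berkes, Liu and Wu (2014). Lemma A.1 is the usual Gaussian proof of the little Grothendieck inequality. The counterexample adapts that of Brown and Zhang, and the Gaussian calculation behind Proposition 4.2 is that of Korostelev (1993) and Donoho (1994).

Section 2 describes the experiments, Section 3 states the main theorems, and Section 4 applies them to SCRs. Assumptions are collected in Section 5. Proofs are in Sections A and B.

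## 2 Preliminaries

We write $|\cdot|$ for the Euclidean norm of a vector and the Hilbert–Schmidt norm of a matrix or tensor. The law of $V$ is $\mathcal L(V)$, and $\|\mu-\nu\|$ is the total variation distance. The symbol $\mathbf N$ denotes a standard Gaussian vector independent of everything else. Constants $c,C>0$ do not depend on $n$, $K$ or the unknown parameter.

For experiments $\mathcal E=\{P_f\}$ and $\mathcal E'=\{P'_f\}$ with the same parameter set, the Le Cam distance is
$$\Delta(\mathcal E,\mathcal E')=\max\Big\{\inf_{\mathsf A}\sup_f\|\mathsf AP_f-P_f'\|,\ \inf_{\mathsf R}\sup_f\|\mathsf RP_f'-P_f\|\Big\},$$
where $\mathsf A$ and $\mathsf R$ are Markov kernels that do not depend on $f$.

### 2.1 Time series models

By a *chain* we mean a process $Z_t=(X_t,Y_t)$ on standard Borel spaces such that $Y_t$ has density $p(\cdot\mid X_t)$ given $X_t$ and the past, and $X_{t+1}=\tau(Z_t)$ for a fixed measurable map $\tau$. Lag vectors are the main example.

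Let $\mathcal H^\beta(L)$ be the set of functions on $[0,1]^D$ that are bounded by $L$ and whose partial derivatives of order $\lceil\beta\rceil-1$ are Hölder with exponent $\beta-\lceil\beta\rceil+1$ and constant $L$.

**Model I (regression function).** Here $Y_t\in\mathbb R$, $D=d\ge1$, $\mathcal F=\mathcal H^\beta(L)$ and
$$p_f(y\mid x)=q(y;f(x)).$$
The family $q$ is known and satisfies (B1)–(B3), with Fisher information $I(u)$. Outside $[0,1]^d$, $f$ equals a known measurable function bounded by $L$. Examples are $Y_t=f(X_t)+\varepsilon_t$ and $Y_t=e^{f(X_t)}\varepsilon_t$ with Gaussian, logistic or Student innovations.

**Model II (conditional density).** Here $Y_t\in[0,1]^{d_Y}$, $d\ge 0$, $D=(d+1)d_Y$, $L>1$ and $p_f(y\mid x)=f(x,y)$, with
$$\mathcal F=\Big\{f\in\mathcal H^\beta(L):\ f\ge1/L,\ \int f(x,y)\,dy=1\text{ for all }x\Big\}.$$
The case $d=0$ is multivariate density estimation.

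In both models $X_t$ has a unique stationary density $\pi_f$. Let $\mathcal E_n$ be the experiment of observing a stationary stretch $Z_1,\dots,Z_n$, with $f\in\mathcal F$. Define the design point $w$, the score $\psi_f$ and the information density $\lambda_f$ as follows.

| | $w$ | $\psi_f(x,y)$ | $\lambda_f(w)$ |
|---|---|---|---|
| Model I | $x$ | $(\partial_u\log q)(y;f(x))$ | $I(f(x))\,\pi_f(x)$ |
| Model II | $(x,y)$ | $1/f(x,y)$ | $\pi_f(x)/f(x,y)$ |

We call $f_0\in\mathcal F$ *interior* if it satisfies the constraints defining $\mathcal F$ with some $L'<L$.

### 2.2 Gaussian experiments

Divide $[0,1]^D$ into congruent cubes of side $h\le 1/2$. The sieve consists of the piecewise polynomials of degree less than $\lceil\beta\rceil$ in each variable. In Model II we keep only those that integrate to zero in $y$ for every $x$. Let $b=(b_1,\dots,b_K)^\top$ be an orthonormal basis in $L^2[0,1]^D$, extended by zero outside the cube. Then $K\asymp h^{-D}$. Put
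$$\theta(f)=\int fb,\qquad J_f=\int bb^\top\lambda_f .$$
For $g=f-f'$ with $f,f'\in\mathcal F$,
$$\sup_w|b(w)|^2\le CK,\qquad \|g-\theta(g)^\top b\|_\infty\le CK^{-\beta/D}.\tag{2.1}$$
These are the standard bounds for piecewise polynomial projection. They apply to Model II because this projection preserves the constraint $\int g\,dy=0$.

The *Gaussian sieve experiment* $\mathcal G_{n,K}$ observes
$$T\sim N\big(\theta(f),\,J_f^{-1}/n\big),\qquad f\in\mathcal F.$$
Its covariance is the sandwich covariance of M-regression when the loss is the negative log-likelihood.

Fix $A>0$, and for $f_0\in\mathcal F$ let
$$\mathcal F_n(f_0)=\big\{f\in\mathcal F:\|f-f_0\|_\infty\le A(\log n/n)^{\beta/(2\beta+D)}\big\}.$$
The radius is the usual minimax rate in the supremum norm. We consider three experiments on this set:

- $\mathcal E_n(f_0)$ is the restriction of $\mathcal E_n$.
- $\mathcal I_n(f_0)$ observes $n$ independent pairs with density $\pi_{f_0}(x)p_f(y\mid x)$.
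- $\mathcal W_n(f_0)$ observes $dV(w)=f(w)\,dw+(n\lambda_{f_0}(w))^{-1/2}d\mathbb B(w)$ on $[0,1]^D$, where $\mathbb B$ is a Brownian sheet.

## 3 Investigating the Gaussian Structure of the Time Series

We first approximate the law of a perturbed score in total variation. We then show that this statistic is approximately sufficient, and finally apply both facts to the sieve.

### 3.1 Gaussian approximation in total variation

**Theorem 3.1.** *Consider a chain satisfying (A1), with any initial law. Let $\zeta$ take values in $\mathbb R^K$ and satisfy $\int\zeta(x,y)p(y\mid x)\,dy=0$ for every $x$. Suppose that the stationary covariance $\Sigma$ of $\zeta(Z_t)$ has eigenvalues in $[1/2,2]$, and that $|\zeta|\le C_0n^{1/4-\delta}$ for some $\delta\in(0,1/4)$. Then, for $n\ge2$,*
$$\Big\|\mathcal L\Big(n^{-1/2}\sum_{t=1}^n\zeta(Z_t)+n^{-1/4}\mathbf N\Big)-N(0,\Sigma)\Big\|\le Cn^{-\delta}\log n .$$
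*The constant depends only on $\delta$, $C_0$ and the constants in (A1).*

No density is assumed for $\zeta(Z_t)$, and its coordinates need not have local support. When $|\zeta|\le C\sqrt K$, the theorem allows $K=n^{1/2-2\delta}$.

### 3.2 Equivalence in growing dimension

**Theorem 3.2.** *Let $p$ satisfy (A1). Let $z$ take values in $\mathbb R^K$, with $\int z\,p(y\mid x)\,dy=0$ for every $x$ and with stationary covariance $I$. Suppose that, for some $\delta\in(0,1/4)$ and $\Theta\subset\mathbb R^K$,*
$$|z|\le n^{1/4-\delta},\qquad \sup_{\theta\in\Theta}\|\theta^\top z\|_\infty\le n^{-1/4-\delta}.$$
*Let $P_{\theta,x}$ be the law of $Z_1,\dots,Z_n$ under $p_\theta=p\,(1+\theta^\top z)$ with $X_1=x$. Put*
$$\hat T=n^{-1}\sum_{t=1}^nz(Z_t)+n^{-3/4}\mathbf N.$$
*There are kernels $\mathsf R_x$, measurable in $x$, such that for all $\theta\in\Theta$ and all $x$,*
$$\|\mathcal L_{\theta,x}(\hat T)-N(\theta,I/n)\|+\|\mathsf R_xN(\theta,I/n)-P_{\theta,x}\|\le Cn^{-\delta}\log n .$$

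### 3.3 Nonparametric equivalence and its threshold

**Theorem 3.3.** *In Model I or II, let $\beta>D/2$ and suppose that, for some $\delta>0$,*
$$n^{D/(2\beta)+\delta}\le K\le n^{1/2-\delta}.\tag{3.1}$$
*Then $\Delta(\mathcal E_n,\mathcal G_{n,K})\le Cn^{-\kappa}$, where $\kappa>0$ depends only on $\beta$, $D$ and $\delta$.*

The range (3.1) is nonempty for small $\delta$ exactly when $\beta>D/2$. The next theorem shows that equivalence with white noise breaks down at the same point.

**Theorem 3.4.** *Consider Model I or II.*

*(i) If $\beta>D/2$, there is $\kappa>0$ such that*
$$\sup_{f_0\in\mathcal F}\Big\{\Delta\big(\mathcal E_n(f_0),\mathcal W_n(f_0)\big)+\Delta\big(\mathcal E_n(f_0),\mathcal I_n(f_0)\big)\Big\}\le Cn^{-\kappa}.$$

*(ii) If $0<\beta\le D/2$, then $\liminf_n\Delta(\mathcal E_n(f_0),\mathcal W_n(f_0))>0$ for every interior $f_0$.*

## 4 SCR construction

A *procedure* is a possibly randomized measurable function of the observations. Composing a procedure with the kernels of Theorem 3.3 gives the following.

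**Corollary 4.1.** *Under the conditions of Theorem 3.3, each procedure in $\mathcal G_{n,K}$ has a counterpart in $\mathcal E_n$ whose output has the same law up to $Cn^{-\kappa}$ in total variation, uniformly over $\mathcal F$. The converse also holds.*

In particular, coverage probabilities and distributions of widths agree up to $Cn^{-\kappa}$. The procedure may select a resolution from the data, threshold coefficients or impose shape constraints. In Model II the target may be any family of conditional M-functionals, such as the conditional quantiles at all levels.

The corollary also transfers optimality. Take Model I with $d=1$ and $1/2<\beta\le1$, and define
$$r_f(x)=L^{1/(2\beta+1)}\Big(\frac{(\beta+1)\log n}{2\beta^2\,n\,I(f(x))\,\pi_f(x)}\Big)^{\beta/(2\beta+1)}.$$

**Proposition 4.2.** *In this setting, fix $\epsilon\in(0,1)$.*

*(i) There is a band in $\mathcal E_n$ which, with probability tending to one uniformly over $\mathcal F$, covers $f$ on $[0,1]$ and has half-width at most $(1+\epsilon)r_f(x)$ at every $x$.*

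*(ii) Suppose that a band with half-width $\hat r$ has coverage at least $1-\alpha-o(1)$ uniformly over $\mathcal F$. Then, for every interval $U\subset[0,1]$ of positive length,*
$$\liminf_n\ \sup_{f\in\mathcal F}P_f\big(\hat r(x)>(1-\epsilon)r_f(x)\text{ for some }x\in U\big)\ge1-\alpha .$$

The band in (i) uses $\beta$ and $L$, and it covers the true function without loss of width from undersmoothing.

## 5 Definitions and assumptions

Let $P$ denote the transition kernel of $(X_t)$.

- **(A1)** There are $\ell\ge1$, $c_0>0$ and a probability measure $\nu$ such that $P^\ell(x,\cdot)\ge c_0\nu$ for all $x$.

This is Doeblin's condition. Lemma B.1 shows that it holds uniformly in Models I and II. In Model I we assume the following, for $u\in[-L,L]$.

- **(B1)** The Lebesgue density $q(y;u)$ is positive, jointly continuous and twice continuously differentiable in $u$. Both $q$ and $\partial_uq$ are bounded.
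- **(B2)** We have $\sup_u\int(\partial_u^2\sqrt q)^2dy<\infty$, $\inf_uI(u)>0$, and $\sup_u\int|\partial_u\log q|^kq\,dy<\infty$ for every $k$.
- **(B3)** For some Borel set $B_0$, the function $G(u)=\int_{B_0}q(y;u)\,dy$ satisfies $G(u')-G(u)\ge c(u'-u)$ whenever $u'>u$.

Condition (B3) is used only to construct a pilot estimator. Take $B_0=(0,\infty)$ for location families and $B_0=\{|y|>1\}$ for scale families. The moment condition in (B2) concerns the score, so Cauchy innovations are allowed.

## A Proofs

We may assume throughout that $n$ is large.

### A.1 Basic facts

**Mixing.** Under (A1), the stationary law $\pi$ satisfies $\sup_x\|P^k(x,\cdot)-\pi\|\le(1-c_0)^{\lfloor k/\ell\rfloor}$. Fix $M\asymp\log n$ such that this is at most $n^{-20}$ for $k\ge M$.

For a bounded function $\varphi$, put $v(x)=\int\varphi\,p(y\mid x)\,dy$ and $u=\sum_{k\ge0}P^k(v-\pi v)$. Then $\sup|u|\le C\sup|v|$, and
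$$\varphi(Z_t)-\pi v+u(X_{t+1})-u(X_t)\tag{A.1}$$
is a function of $Z_t$ with conditional mean zero. If $\varphi$ is real, $|\varphi|\le a$ and $V=\sum_{t\le n}\varphi(Z_t)$, the Azuma–Hoeffding inequality therefore gives, for any initial law and all real $s$,
$$|EV-n\,\pi v|\le Ca,\qquad\log Ee^{s(V-EV)}\le C(ns^2a^2+|s|a).\tag{A.2}$$

**Bessel's inequality.** If $\mu$ is a measure, $\int vv^\top d\mu\preceq\lambda I$ and $F$ is tensor valued, then
$$\Big|\int v\otimes F\,d\mu\Big|^2\le\lambda\int|F|^2d\mu .\tag{A.3}$$
To see this, apply Cauchy–Schwarz to $\int(a^\top v)F_i\,d\mu$ for each coordinate $F_i$, maximize over unit vectors $a$, and sum over $i$.

**Gaussian comparison.** If the eigenvalues of $\Sigma$ and $\Sigma'$ lie in $[c,C]$, Pinsker's inequality gives
$$\|N(m,\Sigma)-N(m',\Sigma')\|\le C(|m-m'|+|\Sigma-\Sigma'|).\tag{A.4}$$
By conditioning, for any random vectors $V$ and $V'$,
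$$\|\mathcal L(V+\sigma\mathbf N)-\mathcal L(V'+\sigma\mathbf N)\|\le E\min(1,|V-V'|/\sigma).\tag{A.5}$$

### A.2 Lemmas for regularity

Call a random vector *$s$-regular* if it has an independent nondegenerate Gaussian summand and its density $\phi$ satisfies $\int|a^\top\nabla\phi|\le|a|/s$ for all $a$. The first requirement only ensures that $\phi$ is smooth with integrable derivatives. A Gaussian vector with covariance at least $s^2I$ is $s$-regular.

**Lemma A.1.** *Let $V$ be a sum of $m$ independent $s$-regular vectors. Let $|g|\le1$ and $H(v)=Eg(v+V)$. Then $|\nabla^jH|\le(2/s)^j$ for $1\le j\le m$.*

*Proof.* For an $s$-regular density $\phi$ and a linear map $F$ into any Euclidean space,
$$\int|F\nabla\phi|=\sqrt{\pi/2}\;E\int|(F^\top\mathbf N)^\top\nabla\phi|\le\frac2s|F|.\tag{A.6}$$
Let $\phi_1,\dots,\phi_m$ be the densities of the summands and let $F$ be a tensor of order $j$. Placing one derivative on each of the first $j$ factors of the convolution gives
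$$|\langle F,\nabla^jH(v)\rangle|\le\int\big|F\big(\nabla\phi_1(y_1),\dots,\nabla\phi_j(y_j)\big)\big|\,dy_1\cdots dy_j .$$
Integrate out $y_j,\dots,y_1$ in turn, using (A.6) each time. The result is at most $(2/s)^j|F|$. ∎

The next lemma is the amplification step.

**Lemma A.2.** *Let $S=\sum_ke_kx_k$, where the $e_k$ are independent random signs and the $x_k\in\mathbb R^K$ are fixed. Suppose that $|x_k|\le r\le s$ and that $\Gamma=\sum_kx_kx_k^\top$ satisfies $c_1I\preceq\Gamma\preceq I$. Let $V$ be as in Lemma A.1, with $m\ge2$, and independent of $S$. Then $S+V$ is $s'$-regular, where*
$$\frac1{s'}=\frac{C_m}{c_1}\Big[1+\frac1s\Big\{\frac rs+\sqrt K\Big(\frac rs\Big)^{m-1}\Big\}\Big].$$

*Proof.* Write $\tanh u=\sum_{j\ge1}t_ju^j$, so that $t_1=1$. For a random sign $e$ and $F\in C^m[-1,1]$,
$$\Big|E\,eF(e)-\sum_{j=1}^{m-1}t_jEF^{(j)}(e)\Big|\le C_m\|F^{(m)}\|_\infty.\tag{A.7}$$
Indeed, comparing coefficients in $\sinh u=\tanh u\cosh u$ shows that the left side vanishes for polynomials of degree less than $m$. Taylor's theorem gives the general case.

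Let $H$ be as in Lemma A.1 and let $|a|=1$. Apply (A.7) to each sign $e_k$, multiply by $a^\top x_k$ and sum over $k$. This gives
$$E[(a^\top S)H(S)]=\sum_{j=1}^{m-1}t_j\Big\langle\sum_k(a^\top x_k)x_k^{\otimes j},\,E\nabla^jH(S)\Big\rangle+R,$$
where
$$|R|\le C_ms^{-m}\sum_k|a^\top x_k||x_k|^m\le C_ms^{-m}r^{m-1}\sqrt K .$$
The last step uses Cauchy–Schwarz and $\operatorname{tr}\Gamma\le K$.

The left side of the identity is at most one in absolute value. By (A.3) with counting measure,
$$\Big|\sum_k(a^\top x_k)x_k^{\otimes j}\Big|^2\le\sum_k(a^\top x_k)^2|x_k|^{2j-2}\le r^{2j-2}.$$
So the terms with $j\ge2$ total at most $C_mr/s^2$. The term with $j=1$ equals $-\int g\,(\Gamma a)^\top\nabla\phi$, where $\phi$ is the density of $S+V$. Take the supremum over $g$ and use $\Gamma\succeq c_1I$. ∎

### A.3 Proof of Theorem 3.1

Put $\sigma=n^{-1/4}$, $B=C_0n^{1/4-\delta}$, $\xi_t=\zeta(Z_t)/\sqrt n$ and $S_t=\sum_{i\le t}\xi_i$. Note that $K\le2B^2$.

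The chain can be coupled with a stationary one so that they agree after time $M$, except with probability $n^{-20}$. By (A.5), changing or deleting $M$ summands costs at most
$$2MB/(\sigma\sqrt n)\le Cn^{-\delta}\log n.\tag{A.8}$$
We may therefore assume stationarity. Let $n'=\lfloor n/2\rfloor$.

**Lemma A.3.** *There is a law $\mu$ with $\|\mu-\mathcal L(S_{n'}+\sigma\mathbf N)\|\le Cn^{-\delta}$ such that, whenever $|g|\le1$, the function $H(v)=\int g(v+y)\mu(dy)$ satisfies $|\nabla^jH|\le C$ for $j\le4$.*

*Proof.* **Conditional signs.** Divide $\{1,\dots,n'\}$ into blocks of length $4M$ and a shorter remainder. Let $U_k$ be the sum of $\xi_t$ over block $k$. Given the states $X_t$ at all block boundaries, the blocks and the remainder are independent.

Draw conditionally independent copies $U_k'$, and put $x_k=(U_k-U_k')/2$. Replacing each $U_k$ by $(U_k+U_k')/2+e_kx_k$, with independent signs $e_k$, does not change the law of $S_{n'}$. Conditionally on everything except the signs, the new sum is a constant plus $\sum_ke_kx_k$. Also $|x_k|\le r:=4MB/\sqrt n$.

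**Their covariance.** Fix a unit vector $a$ and put $v=a^\top\Sigma a$. Let $U^\circ$ be the sum of the first $3M$ terms of $U_1$, and let $\varphi(X_1,X_{4M+1})=E[a^\top U^\circ\mid X_1,X_{4M+1}]$, chosen with $|\varphi|\le r\le1$. By mixing and $E[U^\circ\mid X_1]=0$,
$$E\varphi^2=E[a^\top U^\circ\varphi]=E\Big[a^\top U^\circ\!\int\varphi(X_1,x')\pi(dx')\Big]+O(n^{-20})=O(n^{-20}).$$
The last $M$ terms of $a^\top U_1$ have variance $Mv/n$. Hence the conditional mean of $a^\top U_1$ given both endpoints has variance at most $2Mv/n$. The total variance is $4Mv/n$, and $E(a^\top x_1)^2$ is half the mean conditional variance. Therefore
$$(M/n)\Sigma\preceq Ex_kx_k^\top\preceq(2M/n)\Sigma .$$

If $|k-l|\ge2$, the law of $(x_k,x_l)$ is within $n^{-20}$ of the product of its marginals. So, for any set $\mathcal J$ of blocks,
$$E\Big|\sum_{k\in\mathcal J}(x_kx_k^\top-Ex_kx_k^\top)\Big|^2\le Cnr^4\le Cn^{-4\delta}\log^4n .$$
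Split the blocks into a fixed number $G$ of nearly equal groups. There are about $n/(8M)$ blocks. By Chebyshev's inequality, with probability at least $1-Cn^{-\delta}$ every group $\mathcal J$ satisfies
$$\frac1{32G}I\preceq\sum_{k\in\mathcal J}x_kx_k^\top\preceq I.\tag{A.9}$$
We condition on a realization satisfying (A.9).

**Iteration.** Let $k_0=\lceil1/(2\delta)\rceil$ and $m=k_0+2$. Then $\sqrt K\,n^{-(m-2)\delta/2}\le C$. Take four complete $m$-ary trees of height $k_0$, and let $G$ be their total number of internal nodes. Attach the sign sum of one group to each internal node. Split $\sigma\mathbf N$ into independent identically distributed Gaussian vectors, one for each leaf.

We claim that the sum over a subtree of height $i$ is $s_i$-regular, where
$$s_i=c_i\min(1,n^{-1/4+i\delta/2})$$
for constants $c_i>0$. This holds for leaves. If it holds at height $i$, then $r/s_i\le n^{-\delta/2}$ for large $n$. Apply Lemma A.2 to a node at height $i+1$ and its $m$ independent subtrees. It gives
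$$1/s'\le C(1+n^{-\delta/2}/s_i),$$
which proves the claim at height $i+1$.

The four roots thus give four independent $c$-regular vectors. Lemma A.1 bounds the first four derivatives of the conditional version of $H$. These bounds are preserved by translation and averaging. So we may take $\mu$ to be the law conditioned on (A.9). ∎

**Lemma A.4.** *If $|\nabla^jH|\le C$ for $j\le4$, then for $k\le n$ and $V\sim N(0,k\Sigma/n)$ we have $|EH(S_k)-EH(V)|\le Cn^{-\delta}$.*

*Proof.* We use Lindeberg's method. Let $g_t\sim N(0,\Sigma/n)$ be independent of each other and of the chain. Put $H_t(v)=EH(v+\sum_{t<i\le k}g_i)$, which satisfies the same derivative bounds as $H$. The difference to be bounded is
$$\sum_{t\le k}E\big[H_t(S_{t-1}+\xi_t)-H_t(S_{t-1}+g_t)\big].$$
Put $F_t=\xi_t^{\otimes2}-\Sigma/n$, so that $|F_t|\le2B^2/n$. The first-order Taylor terms vanish by the martingale property. The $t$th summand is therefore
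$$\tfrac12E\langle\nabla^2H_t(S_{t-1}),F_t\rangle+\tfrac16E\langle\nabla^3H_t(S_{t-1}),\xi_t^{\otimes3}\rangle+O(B^4/n^2).$$
For $t\le2M+1$ this is $O(B^2/n)$.

For larger $t$, put $S'=S_{t-1-M}$, $S''=S_{t-1-2M}$ and $U=S_{t-1}-S'$. In Hilbert–Schmidt norm,
$$\nabla^2H_t(S_{t-1})=\nabla^2H_t(S')+\nabla^3H_t(S'')[U]+O(M^2B^2/n),$$
$$\nabla^3H_t(S_{t-1})=\nabla^3H_t(S'')+O(MB/\sqrt n).$$
Up to $n^{-20}$ in total variation, $S'$ is independent of the centered matrix $F_t$, and $S''$ is independent of $(U,\xi_t)$. So the summand equals
$$\Big\langle E\nabla^3H_t(S''),\ \tfrac12E[U\otimes F_t]+\tfrac16E\xi_t^{\otimes3}\Big\rangle+O(M^2B^4/n^2).$$
By (A.3), the second tensor has norm at most $C\sqrt M\,B^2n^{-3/2}$. Summing over $t$ gives the bound $C(MB^2/\sqrt n+M^2B^4/n)\le Cn^{-\delta}$. ∎

*Proof of Theorem 3.1.* Delete the $M$ summands following time $n'$, at the cost (A.8). By mixing, we may then replace the sum $S^*$ of the later terms by a copy independent of $S_{n'}$. Let $V_1$ and $V_2$ be independent centered Gaussian vectors with the covariances of $S_{n'}$ and $S^*$.

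For $|g|\le1$, Lemmas A.3 and A.4 give
$$Eg(S_{n'}+\sigma\mathbf N+S^*)=Eg(S_{n'}+\sigma\mathbf N+V_2)+O(n^{-\delta}).$$
The vector $\sigma\mathbf N+V_2$ is a sum of four independent $c$-regular Gaussian vectors. By Lemmas A.1 and A.4, we may therefore replace $S_{n'}$ by $V_1$, with the same error.

The resulting Gaussian vector has covariance $(1-M/n)\Sigma+\sigma^2I$. This differs from $\Sigma$ by $O(\sqrt{K/n})$ in Hilbert–Schmidt norm, and (A.4) finishes the proof. ∎

### A.4 Proof of Theorem 3.2

Put $B=n^{1/4-\delta}$, $\gamma=n^{-1/4-\delta}$ and $\sigma=n^{-1/4}$. Let $S=n^{-1/2}\sum_tz(Z_t)$ and $U=S+\sigma\mathbf N=\sqrt n\,\hat T$. We have $|\theta|\le\gamma$ and $K\le B^2$. Since $p_\theta\ge p/2$, condition (A1) holds uniformly in $\theta$. Let $\pi_\theta$ be the stationary law under $p_\theta$, and let $E_0$ denote stationary expectation under $p$.

**The law of $U$.** Start the $\theta$-chain from $\pi_0$. After $M$ steps, its law has a density $\varphi$ with respect to $\pi_0$ satisfying $(1-\gamma)^M\le\varphi\le(1+\gamma)^M$. Thus
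$$\|\pi_\theta-\varphi\pi_0\|\le n^{-20},\qquad|\varphi-1|\le CM\gamma.\tag{A.10}$$

Under $p_\theta$, the conditional mean of $z$ is $v(x)=\int z\,(z^\top\theta)\,p\,dy$, and $|v|\le B\gamma$. Let $m_\theta=\pi_\theta v$. By (A.10) and (A.3),
$$|m_\theta-\theta|\le\big|E_0[(\varphi(X)-1)(z^\top\theta)z]\big|+Cn^{-20}\le CM\gamma^2 .$$
Hence $\sqrt n\,|m_\theta-\theta|\le Cn^{-2\delta}\log n$.

Let $\zeta$ be the martingale difference (A.1) associated with $z$ under $p_\theta$. Then $|\zeta-z|\le CB\gamma=Cn^{-2\delta}$, and
$$S=\sqrt n\,m_\theta+n^{-1/2}\sum_t\zeta(Z_t)+O(n^{-1/2}).$$
By (A.10), the stationary second moment matrix of $z$ under $p_\theta$ is within $CM\gamma$ of $I$ in operator norm. Applying (A.3) to the cross terms, the covariance $\Sigma_\theta$ of $\zeta$ satisfies
$$|\Sigma_\theta-I|\le C(\sqrt KM\gamma+B\gamma)\le Cn^{-2\delta}\log n .$$
Theorem 3.1, (A.4) and (A.5) now give
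$$\|\mathcal L_{\theta,x}(U)-N(\sqrt n\,\theta,I)\|\le Cn^{-\delta}\log n.\tag{A.11}$$

**Sufficiency of $U$.** Let $\bar P_\theta$ be the joint law of the data and $\mathbf N$, given $X_1=x$. Then
$$\frac{d\bar P_\theta}{d\bar P_0}=\exp(\sqrt n\,\theta^\top S+R),\qquad R=\sum_t\big\{\log(1+\theta^\top z(Z_t))-\theta^\top z(Z_t)\big\}.$$
Each summand of $R$ is at most $\gamma^2$ in absolute value.

Define a probability measure by $d\bar Q_\theta\propto\exp(\sqrt n\,\theta^\top U)\,d\bar P_0$. Then $d\bar Q_\theta/d\bar P_\theta\propto e^{V}$, where $V=\sigma\sqrt n\,\theta^\top\mathbf N-R$. Taking expectations under $\bar P_\theta$ and using (A.2),
$$\mathrm{KL}(\bar P_\theta\,\|\,\bar Q_\theta)=\log Ee^{V-EV}\le\tfrac12\sigma^2n\gamma^2+C(n\gamma^4+\gamma^2)\le Cn^{-2\delta}.$$
So $\|\bar P_\theta-\bar Q_\theta\|\le Cn^{-\delta}$.

The statistic $U$ is exactly sufficient for $\{\bar Q_\theta\}$. Under each $\bar Q_\theta$, the law of the data $\omega$ given $U=u$ is proportional to
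$$\exp\{-|u-S(\omega)|^2/(2\sigma^2)\}\,P_{0,x}(d\omega).$$
Let $\mathsf R_x$ apply this kernel to $\sqrt n$ times its input. It is measurable in $x$, and its error is at most the bound (A.11) plus $2\|\bar P_\theta-\bar Q_\theta\|$. ∎

### A.5 Proof of Theorem 3.3

Since $\beta>D/2$, we can choose $0<\eta\le\delta/4$ with
$$(1/4+\eta)(2+D/\beta)<1.\tag{A.12}$$
Put $\gamma_n=n^{-1/4-\eta}$ and $\kappa=\eta/4$. Let $n/3\le m\le n$, and let $P^m_{f,x}$ be the law of $m$ observations started at $x$. We use Lemma B.1 throughout.

**Lemma A.5.** *For each $f_0\in\mathcal F$ there are kernels $\mathsf A_{f_0}$ and $\mathsf R_{f_0,x}$ with the following property. For every $x$ and every $f\in\mathcal F$ with $\|f-f_0\|_\infty\le\gamma_n$,*
$$\|\mathsf A_{f_0}P_{f,x}^m-N(\theta(f),J^{-1}/m)\|+\|\mathsf R_{f_0,x}N(\theta(f),J^{-1}/m)-P^m_{f,x}\|\le Cn^{-\kappa},$$
*both for $J=J_{f_0}$ and for $J=J_f$.*

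*Proof.* Write $p=p_{f_0}$ and $\psi=\psi_{f_0}$. Let $\bar z$ be $b\,\psi\,1\{|\psi|\le n^{\eta/4}\}$ minus its conditional mean given $x$, and let $\bar J$ be its stationary covariance under $p$. Since $b\psi$ has conditional mean zero and $\psi$ has bounded conditional moments of all orders,
$$\sup_x\int|\bar z-b\psi|^2p\,dy\le Cn^{-20},\qquad|\bar J-J_{f_0}|\le Cn^{-9}.$$
In particular, the eigenvalues of $\bar J$ lie in $[c,C]$.

Put $\vartheta=\theta(f)-\theta(f_0)$. By (2.1) and (3.1),
$$|\bar z|\le Cn^{1/4-\delta/2+\eta/4},\qquad|\vartheta^\top\bar z|\le Cn^{-1/4-3\eta/4}.$$
Thus Theorem 3.2 applies with sample size $m$, exponent $\eta/2$, score $z=\bar J^{-1/2}\bar z$ and parameter $\bar J^{1/2}\vartheta$. It shows that the chain with density $p(1+\vartheta^\top\bar z)$ is equivalent to $N(\theta(f),\bar J^{-1}/m)$, up to $Cn^{-\kappa}$. The forward kernel is the perturbed scoring step
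$$\theta(f_0)+\bar J^{-1}\frac1m\sum_{t=1}^m\bar z(Z_t)+m^{-3/4}\bar J^{-1/2}\mathbf N .$$

Next, (B.1), (2.1) and $\sqrt{1+t}=1+t/2+O(t^2)$ give
$$\sup_x\int\Big(\sqrt{p_f}-\sqrt{p(1+\vartheta^\top\bar z)}\Big)^2dy\le C\big(\gamma_n^4+K^{-2\beta/D}+n^{-1-3\eta}\big)\le Cn^{-1-3\eta}.$$
The Hellinger affinity of two chains with the same start is at least the $m$th power of the smallest one-step affinity. This follows by integrating out the observations from last to first. So the two path laws are within $Cn^{-\eta}$ in total variation.

Finally, $|J_f-J_{f_0}|\le\sqrt K\,\|\lambda_f-\lambda_{f_0}\|_\infty\le C\sqrt K\gamma_n\le Cn^{-\eta}$. By (A.4), we may replace $\bar J$ by either matrix. ∎

**Lemma A.6.** *In each of $\mathcal E_m$ and $\mathcal G_{m,K}$ there is an estimator $\hat f$, with values in a finite subset of $\mathcal F$, such that $\sup_fP_f(\|\hat f-f\|_\infty>\gamma_n)\le C/n$.*

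*Proof.* Let $\mathcal N$ be a finite $n^{-1}$-net of $\mathcal F$ in the supremum norm.

In $\mathcal G_{m,K}$, minimize $\|(T-\theta(f'))^\top b\|_\infty$ over $f'\in\mathcal N$. The supremum of a sieve function is bounded by a constant times its maximum over $O(K)$ fixed points. At each point, $(T-\theta(f))^\top b$ has variance at most $CK/n$. By (2.1), with probability at least $1-C/n$ the estimation error is at most
$$C\big(\sqrt{K\log n/n}+K^{-\beta/D}+n^{-1}\big)=o(\gamma_n).$$

In $\mathcal E_m$, partition $[0,1]^D$ into congruent cubes $Q$ of side comparable to $c\gamma_n^{1/\beta}$. Their volume is $v\asymp\gamma_n^{D/\beta}$. Suppose that $g=f-f'$ has $a=\|g\|_\infty>\gamma_n$. If $c$ is small, then on some cube $g$ has constant sign and $|g|\ge\gamma_n/2$. For $\beta\le1$ this is immediate. For $\beta>1$ it follows from the interpolation inequality $\|\nabla g\|_\infty\le Ca^{1-1/\beta}$.

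In Model I, put $B_Q=Q\times B_0$ and $e_Q=1_Q$. In Model II, put $B_Q=Q$ and $e_Q(x)=\int1_Q(x,y)\,dy$. Let $a_{Q,f}(x)=P_f(Z_t\in B_Q\mid X_t=x)$. Then
$$a_{Q,f}\le Ce_Q,\qquad E_fe_Q(X_t)\asymp v,\qquad|a_{Q,f}-a_{Q,f'}|\le C\|f-f'\|_\infty .$$
Moreover, $a_{Q,f}-a_{Q,f'}\ge c\gamma_ne_Q$ whenever $f-f'\ge\gamma_n/2$ on $Q$. In Model I this is (B3).

Let $\hat f$ minimize over $\mathcal N$ the criterion
$$\Psi(f')=\max_Q\Big|\sum_{t=1}^m\big(1\{Z_t\in B_Q\}-a_{Q,f'}(X_t)\big)\Big|.$$
By (A.12), $n\gamma_n^2v\ge n^{c}$, and hence $nv\ge n^{1/2+c}$. By (A.2), $\sum_te_Q(X_t)\asymp nv$ for all $Q$, with probability at least $1-C/n$. Freedman's (1975) martingale Bernstein inequality then gives $\Psi(f)\le C\sqrt{nv\log n}$, outside a further event of probability $C/n$. Also $\Psi(\hat f)\le\Psi(f)+C$.

On these events, $\|\hat f-f\|_\infty>\gamma_n$ would imply
$$c\gamma_nnv\le\Psi(f)+\Psi(\hat f)\le C\sqrt{nv\log n},$$
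which contradicts $n\gamma_n^2v\ge n^c$. ∎

*Proof of Theorem 3.3.* Let $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$. We show that consecutive experiments in the list
$$\mathcal E_n,\qquad\mathcal E_{n_1}\otimes\mathcal G_{n_2,K},\qquad\mathcal G_{n_1,K}\otimes\mathcal G_{n_2,K},\qquad\mathcal G_{n,K}$$
are within $Cn^{-\kappa}$ of each other.

*First step.* Keep the first $n_1$ observations and compute $\hat f$ from them. They also determine $x=X_{n_1+1}$, and the remaining observations have conditional law $P^{n_2}_{f,x}$. Use $\mathsf A_{\hat f}$ in one direction and $\mathsf R_{\hat f,x}$ in the other. Lemma A.6 and Lemma A.5 with $J=J_f$ give the bound, since the target Gaussian law does not depend on the first $n_1$ observations.

*Second step.* Keep the Gaussian observation and compute a pilot $\tilde f$ from it. Apply Lemma A.5 to $\mathcal E_{n_1}$. In the reverse direction, first draw $X_1$ from $\pi_{\tilde f}$. When the pilot is accurate, this adds an error $\|\pi_f-\pi_{\tilde f}\|\le C\gamma_n$.

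*Third step.* The Gaussian pair $(T_1,T_2)$ is in one-to-one correspondence with the independent vectors
$$T=\frac{n_1T_1+n_2T_2}n\sim N(\theta(f),J_f^{-1}/n),\qquad T'=\sqrt{\frac{n_1n_2}n}\,(T_1-T_2)\sim N(0,J_f^{-1}).$$
In one direction, discard $T'$. In the other, compute a pilot $\check f$ from $T$ and draw $T'$ from $N(0,J_{\check f}^{-1})$. By (A.4), the error is at most $C(\sqrt K\gamma_n+1/n)$. ∎

### A.6 Proof of Theorem 3.4

**Proof of (i).** Choose $\delta$ and $K$ satisfying (3.1), and $\eta$ as in Section A.5. By (A.12), the radius of $\mathcal F_n(f_0)$ is eventually smaller than $\gamma_n$. Replacing the initial law $\pi_f$ by $\pi_{f_0}$ costs $C\gamma_n$. By Lemma A.5, $\mathcal E_n(f_0)$ is therefore within $Cn^{-\kappa}$ of the experiment $\{N(\theta(f),J_{f_0}^{-1}/n)\}$.

The same holds for $\mathcal I_n(f_0)$. Regard the independent pairs as a chain with a one-point state space, and use the same $\bar z$. Its covariance is again $\bar J$, and the one-step Hellinger bound can be integrated over $x$.

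In $\mathcal W_n(f_0)$, replacing $f$ by $f_0+\vartheta^\top b$ costs at most $C\sqrt n\,K^{-\beta/D}\le Cn^{-\delta/2}$. In the resulting model, the statistic
$$\theta(f_0)+J_{f_0}^{-1}\int b\,\lambda_{f_0}\,(dV-f_0\,dw)$$
is sufficient and has law $N(\theta(f),J_{f_0}^{-1}/n)$. This proves (i).

**Proof of (ii).** Fix a large constant $\Lambda$. The constants below do not depend on it. Divide $[0,1]^D$ into $N$ congruent cubes, with $N/n\to\Lambda$. Let $\varphi\ne0$ be smooth and compactly supported in $(0,1)^D$, with integral zero in its last variable. Let $\varphi_j$ be its copy on cube $j$, with the same height. For $s\in\{\pm1\}^N$, put
$$f_s=f_0+c_1N^{-1/2}\sum_js_j\varphi_j .$$
Since $\beta\le D/2$ and $f_0$ is interior, a small fixed $c_1>0$ ensures that $f_s\in\mathcal F_n(f_0)$ for large $n$.

Give $s$ the uniform prior. A decision $\hat s\in\{\pm1\}^N$ receives the bounded gain
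$$\sin\Big(N^{-1/2}\sum_js_j\hat s_j\Big).$$
We compare the expected gains that can be attained in the two experiments.

*White noise.* Take $\hat s_j=\operatorname{sign}\int\varphi_j(dV-f_0\,dw)$. The products $s_j\hat s_j$ are independent, with means $\mu_j\asymp(N\Lambda)^{-1/2}$. For large $\Lambda$, the expected gain is
$$\operatorname{Im}\prod_j\big(\cos N^{-1/2}+i\mu_j\sin N^{-1/2}\big)=e^{-1/2}\sin\Big(N^{-1/2}\sum_j\mu_j\Big)+o(1)\ge c\Lambda^{-1/2}+o(1).$$

*Time series.* At cost $o(1)$, start the chain from $\pi_{f_0}$. Consider any randomized rule. Let $\mathcal J$ be the set of cubes that contain a design point, so that $|\mathcal J|\le n$. The likelihood depends on $s$ only through $(s_j)_{j\in\mathcal J}$. Given these signs, the data and the decision, the other signs are independent and uniform. The expected gain is therefore $E_Pu$, where $P$ is the joint law of $s$, the data and the decision, and
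$$u=(\cos N^{-1/2})^{N-|\mathcal J|}\,\sin\Big(N^{-1/2}\sum_{j\in\mathcal J}s_j\hat s_j\Big).$$

Let $P'$ be the joint law when the data are instead generated from $f_0$, independently of $s$. Then $E_{P'}u=0$ and $E_{P'}u^2\le n/N$. By (B.1) and the affinity bound used in Lemma A.5,
$$H^2:=\int(\sqrt{dP}-\sqrt{dP'})^2\le Cn/N.$$
Since $|u|\le1$,
$$E_Pu=\int u\,(\sqrt{dP}-\sqrt{dP'})^2+2\int u\,\sqrt{dP'}\,(\sqrt{dP}-\sqrt{dP'})\le H^2+2H\sqrt{n/N}\le C/\Lambda .$$

For $\Lambda$ large enough, $c\Lambda^{-1/2}>C/\Lambda$. The optimal expected gains differ by at most $2\Delta(\mathcal E_n(f_0),\mathcal W_n(f_0))$, so this distance stays bounded away from zero. ∎

### A.7 Proof of Proposition 4.2

By (B1), the functions $\pi_f(x)=\int q(x;f(u))\pi_f(u)\,du$ are equicontinuous on $[0,1]$. Hence so are the $\lambda_f$. Put $h_f=(r_f/L)^{1/\beta}$ and $h_n=(\log n/n)^{1/(2\beta+1)}$. Then $h_f\asymp h_n$ and
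$$n\lambda_fr_f^2h_f=(\beta+1)\log n/(2\beta^2).\tag{A.13}$$

**Proof of (i).** By Corollary 4.1 we may work in $\mathcal G_{n,K}$. Let $k_{x,h}$ be the probability density on $[0,1]$ proportional to $(1-|u-x|^\beta/h^\beta)_+$, and let $\hat f_h(x)=\int k_{x,h}\,T^\top b$. For $x\in[h,1-h]$, direct integration and (2.1) give
$$|E\hat f_h(x)-f(x)|\le\frac{Lh^\beta}{2\beta+1}+o(n^{-1/2}),\qquad\int k_{x,h}^2=\frac{\beta+1}{(2\beta+1)h}.$$
For other $x$, the bias is at most $Lh^\beta+o(n^{-1/2})$. Bessel's inequality in $L^2(\lambda_f)$ shows that $\operatorname{Var}\int k\,T^\top b\le\int k^2/(n\lambda_f)$ for every $k\in L^2$.

Consider the Gaussian process $\sqrt{nh}\,(\hat f_h(x)-E\hat f_h(x))$, with $h\in[h_n/C,Ch_n]$ and $x$ in an interval of length $h_n$. By the variance bound, it is Hölder in $L^2$ as a function of $(x/h_n,h/h_n)$. Dudley's bound shows that the expected supremum of its absolute value is $O(1)$.

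Apply Gaussian concentration and a union bound over $O(1/h_n)$ such intervals. With probability tending to one, for all such $h$ and all $x$ at distance at least $Ch_n$ from the endpoints,
$$|\hat f_h(x)-E\hat f_h(x)|\le(1+o(1))\Big(\frac{2(\beta+1)\log n}{(2\beta+1)^2\,nh\lambda_f(x)}\Big)^{1/2}.$$
At $h=(1+o(1))h_f(x)$, (A.13) shows that this is $(1+o(1))\,2\beta r_f(x)/(2\beta+1)$. Adding the bias gives $(1+o(1))r_f(x)$. Near the endpoints only $O(1)$ intervals are involved. There the stochastic error is $o_P(r_f)$, and the same total bound holds.

Let $\tilde f$ be the pilot of Lemma A.6, so that $r_{\tilde f}/r_f\to1$ uniformly in probability. The band with center $\hat f_{h_{\tilde f}(x)}(x)$ and half-width $(1+\epsilon/2)r_{\tilde f}(x)$ has the required properties.

**Proof of (ii).** Take $f_0=0$ and $r=(1-\epsilon/2)\min_Ur_{f_0}$. After shrinking $U$, we may assume that $r>(1-3\epsilon/4)\max_Ur_{f_0}$. Let $h=(r/L)^{1/\beta}$. Choose $N\asymp1/h$ points $x_j$, at least $6h$ apart, with $[x_j-h,x_j+h]\subset U$. The functions
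$$f_s(x)=\sum_js_j(r-L|x-x_j|^\beta)_+,\qquad s\in\{\pm1\}^N,$$
belong to $\mathcal F_n(f_0)$ for a suitable $A$.

In $\mathcal W_n(f_0)$ with the uniform prior, the signs are observed independently. By (A.13), each is misclassified with probability at least $\Phi(-t)$, where $\Phi$ is the standard normal distribution function and
$$t^2=(1-\epsilon/2)^{2+1/\beta}\,\frac{2\log n}{2\beta+1}.$$
Since $N\Phi(-t)\to\infty$, the probability of recovering all the signs tends to zero. By Theorem 3.4(i), the same is true in $\mathcal E_n$.

We have $r_{f_s}/r_{f_0}\to1$ uniformly. So a band that covers $f_s$ and satisfies $\hat r\le(1-\epsilon)r_{f_s}$ on $U$ has half-width less than $r$ there, and its center recovers every sign. The average probability of this event therefore tends to zero. The coverage assumption now gives (ii). ∎

## B Appendix: verification of the model properties

**Lemma B.1.** *In Models I and II the following hold uniformly over $f,f'\in\mathcal F$. Here $g=f'-f$, extended by zero outside the cube.*

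*(i) For every $k$, $\sup_x\int|\psi_f|^kp_f\,dy\le C_k$. Also $\int b(w)\psi_fp_f\,dy=0$ for every $x$, and*
$$\sup_x\int\Big(\sqrt{p_{f'}}-\sqrt{p_f}-\tfrac12g(w)\psi_f\sqrt{p_f}\Big)^2dy\le C\|g\|_\infty^4.\tag{B.1}$$

*(ii) Condition (A1) holds, and $\|\pi_f-\pi_{f'}\|\le C\|g\|_\infty$.*

*(iii) On the cube, $c\le\lambda_f\le C$ and $|\lambda_f-\lambda_{f'}|\le C\|g\|_\infty$. The stationary covariance of $b\psi_f$ is $J_f$.*

*Proof.* (i) In Model I, (B2) gives the moment bounds. Taylor's formula for $u\mapsto\sqrt{q(y;u)}$, with integral remainder, gives (B.1). Differentiating $\|\sqrt q\|_2^2=1$ shows that the score has mean zero. In Model II, $\psi_f$ is bounded and $\int b\psi_fp_f\,dy=\int b\,dy=0$. There (B.1) follows from $f,f'\ge1/L$.

(ii) For $d=0$ there is nothing to prove. For $d\ge1$, the density of $X_{t+d}$ given $X_t$ is a product of $d$ one-step densities. It is bounded above everywhere and bounded below on the unit cube. This gives (A1) with $\ell=d$.

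By (i), the one-step laws under $f$ and $f'$ are within $C\|g\|_\infty$ of each other. Hence
$$\|\pi_f-\pi_{f'}\|\le(1-c_0)\|\pi_f-\pi_{f'}\|+Cd\|g\|_\infty,$$
which proves the second claim.

(iii) The stationary density is the $\pi_f$-average of the $d$-step densities. These are uniformly Lipschitz in $f$ for the supremum norm, by (B1) in Model I and directly in Model II. With (ii), this shows that on the cube $\pi_f$ is bounded above and below and is Lipschitz in $f$.

In Model I, $I(u)=4\|\partial_u\sqrt q\|_2^2$ is bounded above and below and is Lipschitz, by (B2). In Model II, the same is true of $u\mapsto1/u$ on $[1/L,L]$. The bounds on $\lambda_f$ follow. The covariance formula follows from (i) and the definition of $\lambda_f$. ∎

## References

Berkes, I., Liu, W. and Wu, W. B. (2014). Komlós–Major–Tusnády approximation under dependence. *Ann. Probab.* 42.

Brown, L. D. and Low, M. G. (1996). Asymptotic equivalence of nonparametric regression and white noise. *Ann. Statist.* 24.

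Brown, L. D. and Zhang, C.-H. (1998). Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. *Ann. Statist.* 26.

Carter, A. V. (2002). Deficiency distance between multinomial and multivariate normal experiments. *Ann. Statist.* 30.

Cattaneo, M. D., Feng, Y. and Shigida, B. (2025). Uniform estimation and inference for nonparametric partitioning-based M-estimators. arXiv:2409.05715.

Dalalyan, A. and Reiß, M. (2006). Asymptotic statistical equivalence for scalar ergodic diffusions. *Probab. Theory Related Fields* 134.

Dalalyan, A. and Reiß, M. (2007). Asymptotic statistical equivalence for ergodic diffusions: the multidimensional case. *Probab. Theory Related Fields* 137.

Donoho, D. L. (1994). Asymptotic minimax risk for sup-norm loss: solution via optimal recovery. *Probab. Theory Related Fields* 99.

Fang, X. and Koike, Y. (2024). Large-dimensional central limit theorem with fourth-moment error bounds on convex sets and balls. *Ann. Appl. Probab.* 34.

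Freedman, D. A. (1975). On tail probabilities for martingales. *Ann. Probab.* 3.

Golubev, G. K., Nussbaum, M. and Zhou, H. H. (2010). Asymptotic equivalence of spectral density estimation and Gaussian white noise. *Ann. Statist.* 38.

Grama, I. G. and Neumann, M. H. (2006). Asymptotic equivalence of nonparametric autoregression and nonparametric regression. *Ann. Statist.* 34.

Grama, I. and Nussbaum, M. (1998). Asymptotic equivalence for nonparametric generalized linear models. *Probab. Theory Related Fields* 111.

Grama, I. and Nussbaum, M. (2002). Asymptotic equivalence for nonparametric regression. *Math. Methods Statist.* 11.

Korostelev, A. P. (1993). An asymptotically minimax regression estimator in the uniform norm up to exact constant. *Theory Probab. Appl.* 38.

Le Cam, L. (1986). *Asymptotic Methods in Statistical Decision Theory*. Springer.

Ling, Z. (2026). The multivariate Berry–Esseen theorem with an absolute constant. arXiv:2611.02195.

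Liu, M., Yang, J. and Zhou, Z. (2025). Wasserstein and convex Gaussian approximations for non-stationary time series of diverging dimensionality. arXiv:2506.08723.

Liu, W. and Wu, W. B. (2010). Simultaneous nonparametric inference of time series. *Ann. Statist.* 38.

Luo, T. and Zhou, Z. (2026). Simultaneous inference for nonlinear time series, a sieve M-regression approach. arXiv:2605.02253.

Neumann, M. H. and Kreiss, J.-P. (1998). Regression-type inference in nonparametric autoregression. *Ann. Statist.* 26.

Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. *Ann. Statist.* 24.

Reiß, M. (2008). Asymptotic equivalence for nonparametric regression with multivariate and random design. *Ann. Statist.* 36.

Zhilova, M. (2026). Sharp and explicit Berry–Esseen inequalities over convex sets. arXiv:2611.13106.
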